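\documentclass[12pt,reqno,a4paper]{amsart}

\usepackage{amsfonts,amsthm,amsmath,amssymb}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{maintheorem}{Theorem}

\newcommand{\Rr}{{\mathbb{R}}}
\newcommand{\Pp}{{\mathbb{P}}}
\newcommand{\Ee}{{\mathbb{E}}}
\newcommand{\EE}{{\mathcal E}}
\newcommand{\TT}{{\mathcal T}}
\newcommand{\PP}{{\mathcal P}}
\newcommand{\mm}{{\mathfrak m}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Leb}{Leb}

\begin{document}

\title[Ergodic theory of $C^2$ mechanical systems]
{Ergodicity and Lyapunov exponents of $C^2$ mechanical Hamiltonian systems}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We show that the main conclusions of the ergodic theory of Hopf, Anosov and Pesin hold for every mechanical Hamiltonian of class $C^2$, in any dimension. On each compact regular energy surface the entropy formula is valid, the nonuniformly hyperbolic set is a countable union of ergodic components, and a hyperbolic set of positive measure can only be the whole surface, which is then ergodic. We also prove that the geodesic flow of a complete manifold of finite volume and pinched negative curvature is mixing, with no hypothesis on the derivatives of the curvature. The usual H\"older condition is replaced by velocity averaging.
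\end{abstract}

\maketitle

\section{Introduction and statement of the results}

Three classical theorems turn hyperbolicity into statistical information about a conservative system. Uniformly hyperbolic systems are ergodic \cite{Ho,An}. Proper hyperbolic sets have zero volume (see \cite{BR}, and \cite{BL} for the Hamiltonian version). The Lyapunov exponents determine the entropy, and when they do not vanish the ergodic components have positive volume \cite{Pe}. Each proof compares Jacobians along nearby orbits and uses the H\"older continuity of the derivative of the flow. For a Hamiltonian this means a little more than two derivatives.

With exactly two derivatives the flow is only $C^1$, and the usual tools are lost. In that class there are horseshoes of positive measure \cite{Bw}, Anosov foliations that are not absolutely continuous \cite{RY}, hyperbolic orbits without stable manifolds \cite{Pu,BCS} and non-ergodic expanding maps preserving Lebesgue measure \cite{Qu}. The positive results are mostly generic, beginning with the dichotomy of Ma\~n\'e and Bochi \cite{Bo}; see also \cite{ACW}. Bessa and Lopes Dias \cite{BL} obtained this dichotomy for generic $C^2$ Hamiltonians in dimension four. Their proof passes through $C^3$ Hamiltonians to know that a hyperbolic set of positive measure is an Anosov energy surface.

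Here we prove that for the Hamiltonians of mechanics the extra derivative is not needed. The three theorems hold for \emph{every} such Hamiltonian of class $C^2$.

\medskip

Let $Q$ be a smooth manifold of dimension $d\geq2$. A \emph{$C^2$ mechanical Hamiltonian} on $T^*Q$ is a function
$$
H(q,p)=\tfrac12\,|p-\alpha(q)|_g^2+V(q),
$$
where the Riemannian metric $g$, the magnetic potential $\alpha$ (a $1$-form) and the potential $V$ are of class $C^2$. A \emph{regular energy surface} $\EE$ is a connected component of a level set $H^{-1}(e)$ that contains no critical point. When $\EE$ is compact we denote by $\varphi^t$ the Hamiltonian flow on it and by $\mu$ the normalized Liouville measure.

\begin{maintheorem}\label{thmA}
Let $\EE$ be a compact regular energy surface of a $C^2$ mechanical Hamiltonian. If $\EE$ contains a hyperbolic set of positive measure, then $\EE$ is Anosov and $\mu$ is ergodic.
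\end{maintheorem}

In particular, the geodesic flow of a negatively curved $C^2$ metric on a closed connected manifold is ergodic. Moreover, the ergodicity of an Anosov energy surface survives all $C^2$-small perturbations of $g$, $\alpha$ and $V$, and not only the smooth ones. When $d=2$, the closure of an invariant subset of $\EE$ with a dominated splitting is hyperbolic \cite{BL}. So such a set has zero measure unless $\EE$ is Anosov and ergodic.

The next result assumes no uniformity. Let $\chi^+(z)$ be the sum of the positive Lyapunov exponents at $z\in\EE$, counted with multiplicity. Let $\mathcal H\subset\EE$ be the set of points where the only zero exponent is that of the flow direction.

\begin{maintheorem}\label{thmB}
Let $\EE$ be a compact regular energy surface of a $C^2$ mechanical Hamiltonian. Then:
\begin{itemize}
\item the entropy formula $h_\mu(\varphi^1)=\int\chi^+\,d\mu$ holds;
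\item up to a null set, $\mathcal H$ is the union of at most countably many invariant sets of positive measure, on each of which the flow is ergodic.
\end{itemize}
\end{maintheorem}

The same difficulty arises for smooth metrics on noncompact manifolds. The proofs of ergodicity in finite volume that we know assume a uniform control on the continuity of the curvature, usually a bound on its derivatives; see \cite{Ho}, \cite[Chapter 7]{PPS} and \cite{BMW}. Without it, the horocycle foliations of a finite area surface with pinched curvature may fail to be H\"older continuous \cite{BBB}. We remove this hypothesis.

\begin{maintheorem}\label{thmC}
Let $M$ be a complete connected Riemannian manifold of dimension $d\geq2$ and finite volume. Assume that the metric is of class $C^2$ and that the sectional curvatures lie between two negative constants. Then the geodesic flow is ergodic and mixing for the Liouville measure.
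\end{maintheorem}

The reason behind these results is that the rough second derivatives of $H$ depend on the position alone. The variational equation integrates them along curves that cross each region of $Q$ in all directions, so their fast oscillations cancel along most orbits. This is the velocity averaging phenomenon of kinetic theory \cite{GLPS}. It shows that $D\varphi^t$ satisfies a H\"older inequality with an integrable, point-dependent constant, of the kind introduced by Haj{\l}asz \cite{Ha}. We then show that such an inequality is enough, although it says nothing a priori about a given stable or unstable leaf.

Several other ideas are borrowed. Discarding a small set to recover the regularity of a flow is familiar from the work of Crippa and De Lellis \cite{CD}. Our entropy estimate follows Ma\~n\'e \cite{Ma}, and the passage from ergodicity to mixing follows Babillot \cite{Ba}. The entropy formula is known for $C^1$ systems with a suitable dominated splitting \cite{ST} and for smooth maps with singularities \cite{KS}. Its extension to non-smooth systems is also the subject of the recent preprint \cite{X}, and we claim no priority for the abstract entropy inequality in Proposition~\ref{pesin}. Our theorems say nothing about $C^2$ Hamiltonians that are rough in the momenta, and we do not address the Bernoulli property.

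\medskip

Section~\ref{prelim} collects the preliminaries. In section~\ref{proofs} we deduce the theorems from three propositions. The averaging estimates occupy section~\ref{averaging}. The uniformly hyperbolic case is completed in section~\ref{uniform} and the nonuniform one in section~\ref{nonuniform}.

\section{Preliminaries}\label{prelim}

\subsection{Basic notions}

We write $A\lesssim B$ if $A\leq CB$ for a constant $C$, and $A\asymp B$ if $A\lesssim B\lesssim A$. The footpoint projection is denoted by $\pi$.

A compact regular energy surface $\EE$ is a $C^2$ manifold of dimension $2d-1$, and its flow is $C^1$. We fix a $C^2$ embedding of $\EE$ in a Euclidean space. This provides a distance and lets us regard $D\varphi^t(z)$ as a matrix.

The measure $\mu$ is proportional to $\delta(H-e)\,dq\,dp$. Hence, given the position $q$, the velocity $v=\dot q$ is uniformly distributed on the $g$-sphere of radius $\sigma(q)=\sqrt{2(e-V(q))}$. At a point of $\EE$ where $v=0$ we have $dV\neq0$, so $v$ and $d-1$ coordinates of $q$ form a chart of $\EE$. Therefore
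\begin{equation}\label{speed}
\int\sigma^{-1/2}\,d\mu<\infty .
\end{equation}

\subsection{Negative curvature}\label{negative}

Let $M$ be as in Theorem~\ref{thmC}, with curvature tensor $R$ and sectional curvatures in $[-\kappa_2^2,-\kappa_1^2]$. In this case $\EE$ is the unit tangent bundle, $\varphi^t$ is the geodesic flow and $\mu$ is the Liouville probability. Distances, balls and invariant manifolds are always taken in the universal cover, with the Sasaki metric, and functions are lifted. Balls of radius $r\leq1$ in $\EE$ then have volume $\asymp r^{2d-1}$. We freely use comparison geometry, which involves only the curvature bounds \cite[Chapter 2]{PPS}.

Let $\mathsf R(t)$, $t\in\Rr$, be a continuous family of symmetric matrices with spectrum in $[-\kappa_2^2,-\kappa_1^2]$. The Riccati equation $U'+U^2+\mathsf R=0$ has a unique symmetric solution on $\Rr$ with $\kappa_1\leq U\leq\kappa_2$. If $\widetilde U$ corresponds to another family $\widetilde{\mathsf R}$, then $W=U-\widetilde U$ satisfies $W'+UW+W\widetilde U=\widetilde{\mathsf R}-\mathsf R$. Thus
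\begin{equation}\label{riccati}
U(0)-\widetilde U(0)=\int_{-\infty}^0\Phi(t)\,\big(\widetilde{\mathsf R}(t)-\mathsf R(t)\big)\,\Psi(t)\,dt ,
\end{equation}
where $\Phi$, $\Psi$ and their derivatives are $O(e^{\kappa_1t})$.

For $v\in\EE$ let $\mathsf R(v)=R(\cdot,v)v$, acting on $v^\perp$. Solving the Riccati equation for $\mathsf R(\varphi^tv)$ in a parallel frame defines an operator $U(v)$. Its trace is a bounded continuous function on $\EE$.

\subsection{Hyperbolic structure}\label{hyperbolic}

We treat two situations together.
\begin{itemize}
\item[(H)] $\EE$ is a compact regular energy surface and $\Lambda\subset\EE$ is a hyperbolic set. That is, $\Lambda$ is compact and invariant, and $T_\Lambda\EE$ is the sum of the flow direction and of uniformly expanded and contracted invariant bundles, each of dimension $d-1$. We put
$$
\Theta(z)=(z,D\varphi^1(z)),\qquad
S_{a,b}(z)=\log\|\wedge^{d-1}D\varphi^{b-a}(\varphi^az)\| .
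$$
\item[(G)] $\Lambda=\EE$ is as in section~\ref{negative}. We put
$$
\Theta=\tr U,\qquad S_{a,b}(z)=\int_a^b\Theta(\varphi^tz)\,dt .
$$
\end{itemize}
In both cases $\Theta$ is bounded and continuous. Along orbit segments close to $\Lambda$, the function $S_{a,b}$ is additive in the time interval up to a bounded error. It changes by a bounded amount when $a$ and $b$ are moved by at most $1$.

There is $\theta>0$ with the following property. Given $\rho>0$, any two sufficiently close points $x,y\in\Lambda$ have a \emph{bracket} $z=[x,y]$ and a time shift $\tau=\tau(x,y)\in[-\rho,\rho]$, continuous in $(x,y)$, such that for $t\geq0$
\begin{equation}\label{bracket}
\dist(\varphi^{-t}z,\varphi^{-t}x)\leq\rho2^{-\theta t},\qquad
\dist(\varphi^{t}z,\varphi^{t+\tau}y)\leq\rho2^{-\theta t}.
\end{equation}
We denote by $W^u(x)$ a local strong unstable manifold whose points satisfy the first inequality, and by $W^s(x)$ its stable counterpart.

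The next lemma is the part of the volume lemma of \cite{BR} that needs no distortion control.

\begin{lemma}\label{volumes}
There is $\rho_0>0$ such that the following holds. Let $b-a\geq1$ and let the orbit of $z$ stay $\rho_0$-close to $\Lambda$ during $[a,b]$. Put $d\mm=e^{S_{a,b}}d\mu$ and
$$
B_r=\{w\colon\dist(\varphi^tw,\varphi^tz)\leq r\text{ for }a\leq t\leq b\}.
$$
Then, uniformly in $z$, $a$, $b$ and $0<r\leq\rho_0$:
\begin{enumerate}
\item $\mm(B_r)\gtrsim r^{2d-1}$;
\item $\mm\{w\in B_{\rho_0}\colon\dist(\varphi^aw,\varphi^az)\leq r\}\lesssim r^d$;
\item $\mm\{w\in B_{\rho_0}\colon\dist(\varphi^bw,\varphi^tz)\leq r\text{ for some }|t-b|\leq1\}\lesssim r^{d-1}$;
\item for $w\in B_{\rho_0}$,
$$
|S_{a,b}(w)-S_{a,b}(z)|\lesssim1+\int_a^b|\Theta(\varphi^tw)-\Theta(\varphi^tz)|\,dt .
$$
\end{enumerate}
\end{lemma}

\begin{proof}
In case (H), cut a chart around $\varphi^az$ into parallel $(d-1)$-discs tangent to the unstable cone field. By the graph transform, $\varphi^{b-a}$ maps the part of such a disc that lies in $\varphi^aB_{\rho_0}$ into a single disc of bounded size tangent to the cone field. The Jacobian at $\varphi^aw$ is $\asymp e^{S_{a,b}(w)}$. So the $\mm$-mass of a subset of a disc is comparable to the volume of its image.

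The discs passing within $r$ of $\varphi^az$ form a family of transverse measure $\asymp r^d$, which gives (2). The image discs are transverse to the flow, which gives (3). For a small constant $c$, each disc passing within $cr$ of $\varphi^az$ has a part in $\varphi^aB_r$ whose image contains a disc of radius $cr$. This gives (1).

For (4), choose $t_0\in[a,a+1)$ so that the sum of the numbers $\Delta_k=|\Theta(\varphi^{t_0+k}w)-\Theta(\varphi^{t_0+k}z)|$, over $t_0+k\leq b$, is at most the integral. Push a plane of the cone field along each of the two orbits. After $k$ steps the two planes are at distance $\lesssim\vartheta^k+\sum_{i<k}\vartheta^{k-i}\Delta_i$, for some $\vartheta<1$. The logarithms of the next one-step Jacobians differ by at most a constant times this distance plus $\Delta_k$. Summing over $k$ gives (4).

In case (G), item (4) is obvious. The map $(w,t)\mapsto(\pi\varphi^aw,\pi\varphi^tw)$, $t>a$, is injective. Its Jacobian is $\det Y(t)$, where $Y$ is the Jacobi tensor with $Y(a)=0$ and $Y'(a)=I$. Since $Y'Y^{-1}-U$ decays exponentially, $\det Y(t)\asymp e^{S_{a,b}(w)}$ for $|t-b|\leq1/2$. So for such $t$ the measure $d\mm\,dt$ is comparable to the product of the volumes of the two endpoints.

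In (2) the first endpoint lies in a ball of radius $r$ and the second in a ball of bounded radius. In (3) the first lies in a ball of bounded radius and the second is within $O(r)$ of a bounded geodesic segment. Finally, by convexity, all pairs of endpoints within $cr$ of those of $z$ come from $B_r\times[b-r,b+r]$. Hence $r\,\mm(B_r)\gtrsim r^{2d}$.
\end{proof}

\subsection{H\"older continuity in mean}

\begin{definition}
A function $\Theta$ on $\EE$ is \emph{H\"older in mean} if there are $s>0$ and an integrable function $L\colon\EE\to[1,\infty]$ such that, for all $z$ and $w$,
$$
|\Theta(z)-\Theta(w)|\leq(L(z)+L(w))\dist(z,w)^s .
$$
\end{definition}

The function $L$ may be infinite on an entire stable leaf. We therefore replace it by its averages over balls, and set
$$
\omega_j(z)=\frac{2^{-sj}}{\mu(B(z,2^{-j}))}\int_{B(z,2^{-j})}L\,d\mu ,\qquad j\geq0 .
$$

\begin{lemma}\label{thick}
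Let $\Theta$ be continuous and H\"older in mean. Then $\int\omega_j\,d\mu\lesssim2^{-sj}$. If $\dist(z,w)\leq2^{-i}$ with $i\geq1$, then $\omega_i(z)\lesssim\omega_{i-1}(w)$ and
$$
|\Theta(z)-\Theta(w)|\lesssim\sum_{j\geq i}\big(\omega_j(z)+\omega_j(w)\big).
$$
\end{lemma}

\begin{proof}
The first two claims follow from Fubini's theorem and from the inclusion of balls. Let $\Theta_j(z)$ be the average of $\Theta$ over $B(z,2^{-j})$. Then $|\Theta_{j+1}(z)-\Theta_j(z)|\lesssim\omega_j(z)$ and $|\Theta_i(z)-\Theta_i(w)|\lesssim\omega_i(z)+\omega_i(w)$. By continuity, $\Theta_j\to\Theta$ at every point.
\end{proof}

\subsection{Admissible maps}\label{admissible}

Let $\Sigma\subset\Rr^m$ be a bounded Borel set. Let $\nu$ be a probability on $\Sigma$ with bounded positive density, and let $f$ be a measurable bijection of $\Sigma$ preserving $\nu$. Let $A\colon\Sigma\to GL(m,\Rr)$ be measurable.

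\begin{definition}
The pair $(f,A)$ is \emph{admissible} if there are $s\in(0,1)$ and $L\colon\Sigma\to[1,\infty)$, with $\int\log L\,d\nu<\infty$ and $\|A^{\pm1}\|\leq L$, such that for all $x,y\in\Sigma$
\begin{equation}\label{taylor}
\begin{split}
\|A(y)-A(x)\|&\leq(L(x)+L(y))\,|y-x|^{s},\\
|f(y)-f(x)-A(x)(y-x)|&\leq(L(x)+L(y))\,|y-x|^{1+s},
\end{split}
\end{equation}
and if the same inequalities hold for $(f^{-1},A^{-1}\circ f^{-1})$.
\end{definition}

We write $A^n$ for the cocycle generated by $A$. Let $E^u$ be the sum of its Oseledets spaces with positive exponents, and $E^{cs}$ the sum of the others. Put $J_n(x)=|\det A^n(x)|_{E^u(x)}|$.

We recall the Lyapunov norms \cite{BP}. Let $0<\varepsilon\leq\chi/2$, and consider the invariant set where all positive exponents exceed $2\chi$. Almost everywhere on it there are measurable norms $|\cdot|_x$ and a function $\ell\geq L$ such that
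$$
|v|\leq|v|_x\leq\ell(x)|v|,\qquad \ell(f^{\pm1}x)\leq e^\varepsilon\ell(x).
$$
The norm $|v|_x$ is the maximum of the norms of the components of $v$ in $E^u$ and $E^{cs}$. In these norms $A$ expands $E^u$ by at least $e^\chi$ and $E^{cs}$ by at most $e^\varepsilon$. If no exponent lies in $[-2\chi,0]$, we write $E^s=E^{cs}$, and we may assume that $A$ contracts it by $e^{-\chi}$.

\section{Proof of the main theorems}\label{proofs}

\subsection{Three propositions}

The first proposition is the only place where the form of the Hamiltonian matters.

\begin{proposition}\label{regularity}
\begin{enumerate}
\item Let $\EE$ be a compact regular energy surface of a $C^2$ mechanical Hamiltonian, and let $T>0$. There is $L_T\in L^1(\mu)$ such that, for $|t|\leq T$ and $z,w\in\EE$,
$$
\|D\varphi^t(z)-D\varphi^t(w)\|\leq(L_T(z)+L_T(w))\dist(z,w)^{1/48}.
$$
Moreover, $L_T$ is integrable on every compact disc transverse to the flow.
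\item In case {\rm(G)}, the function $\tr U$ is H\"older in mean.
\end{enumerate}
\end{proposition}

Thus $\Theta$ is H\"older in mean in both cases of section~\ref{hyperbolic}. The second proposition is our substitute for the absolute continuity of the invariant foliations.

\begin{proposition}\label{nonsingular}
In case {\rm(H)} or {\rm(G)}, let $N$ be a small ball with $\mu(\Lambda\cap N)>0$. Choose $x$ and $y$ independently in $\Lambda\cap N$ according to $\mu$. Then the law of $[x,y]$ is absolutely continuous with respect to $\mu$. In case {\rm(H)}, so is the law of a point chosen in $W^u(x)$ according to its Riemannian volume.
\end{proposition}

\begin{proposition}\label{pesin}
Let $(f,A)$ be admissible.
\begin{enumerate}
\item The entropy $h_\nu(f)$ is at least the integral of the sum of the positive exponents of $A$.
\item Up to a null set, the set where $A$ has no zero exponent is the union of at most countably many ergodic components of positive measure.
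\end{enumerate}
\end{proposition}

They are proved in sections~\ref{averaging}, \ref{uniform} and~\ref{nonuniform}, respectively.

\subsection{Proof of Theorem~\ref{thmA}}

Let $\Lambda$ be a hyperbolic set with $\mu(\Lambda)>0$, and let $\Lambda'$ be the support of $\mu|_\Lambda$. Choose $x$ and then $z\in W^u(x)$ as in Proposition~\ref{nonsingular}. The law of $z$ is absolutely continuous, so $z$ is almost surely backward recurrent. Since $z$ is backward asymptotic to the closed set $\Lambda$, it belongs to $\Lambda$. By absolute continuity again, it almost surely belongs to $\Lambda'$.

As $\Lambda'$ is closed, $W^u(x)\subset\Lambda'$ for almost every $x\in\Lambda$. By continuity of the local manifolds, this holds for every $x\in\Lambda'$. Reversing time, the same is true of $W^s(x)$. For $x\in\Lambda'$, the points $\varphi^tw$ with $z\in W^u(x)$, $w\in W^s(z)$ and $t$ small form a neighbourhood of $x$, by invariance of domain. So $\Lambda'$ is open and closed, and $\Lambda=\EE$.

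Now let $\psi$ be continuous with compact support, and let $\psi^\pm$ be its forward and backward Birkhoff averages. They agree almost everywhere. By Proposition~\ref{nonsingular} they agree at $[x,y]$ for almost every pair $(x,y)$ in a small ball $N$. For such a pair, \eqref{bracket} gives
$$
\psi^-(x)=\psi^-([x,y])=\psi^+([x,y])=\psi^+(y).
$$
So $\psi^+$ is almost everywhere constant on $N$. Since $\EE$ is connected, it is almost everywhere constant on $\EE$, and $\mu$ is ergodic. \qed

\subsection{Proof of Theorem~\ref{thmB}}

Take finitely many disjoint closed $C^2$ discs transverse to the flow, whose interiors meet every orbit within a time smaller than some $T$. Identify their union $\Sigma$ with a subset of $\Rr^{2d-2}$. Let $f$ be the first return map and $\nu$ the normalized flux measure. Let $\mathcal S\subset\Sigma$ be the set of points whose orbit meets $\partial\Sigma$ during $[-T,T]$. It is contained in finitely many compact $C^1$ hypersurfaces, so $\log\dist(\cdot,\mathcal S)$ is integrable. Outside $\mathcal S$, the map $f$ and the return time are $C^1$ with bounded derivatives. We claim that $f$ and $A=Df$ form an admissible pair, after an invariant null set is removed.

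The matrix $A(x)$ is $D\varphi^{t}(x)$, evaluated at the return time and followed by the projection to $\Sigma$ along the flow. That projection is Lipschitz in the point, and $D\varphi^t$ is Lipschitz in $t$. So Proposition~\ref{regularity} gives the first inequality in \eqref{taylor} on every ball disjoint from $\mathcal S$, with $s=1/48$ and $L=CL_T$.

Suppose that $|y-x|\leq\dist(x,\mathcal S)/10$. Write $r_x(w)=f(w)-f(x)-A(x)(w-x)$. Then
$$
r_x(y)=r_x(w)-r_y(w)+(A(x)-A(y))(w-y).
$$
Express $r_x(w)$ and $r_y(w)$ as integrals along segments, and average over $w\in B(x,|y-x|)$. This gives the second inequality in \eqref{taylor} with $L=C(L_T+L_T^*)$, where $L_T^*$ is the Hardy--Littlewood maximal function on $\Sigma$. By the weak type inequality, $\log L$ is integrable. For all other pairs $x,y$, both inequalities hold once $C\dist(\cdot,\mathcal S)^{-2}$ is added to $L$. The inverse map is treated in the same way, which proves the claim.

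The exponents of $A$ are the transversal exponents of the flow, multiplied by the Birkhoff average of the return time. By Abramov's formula, Proposition~\ref{pesin}(1) gives $h_\mu(\varphi^1)\geq\int\chi^+d\mu$. The opposite inequality holds for all $C^1$ maps of compact manifolds \cite{Ru}. Invariant sets of $f$ correspond to invariant sets of the flow, so the second assertion follows from Proposition~\ref{pesin}(2). \qed

\subsection{Proof of Theorem~\ref{thmC}}

The last paragraph of the proof of Theorem~\ref{thmA} applies in case (G) and gives ergodicity. For mixing we use the argument of \cite{Ba}.

Let $h\in L^2(\mu)$, and let $\psi$ be a weak accumulation point of $h\circ\varphi^t$ as $t\to\infty$. We must show that $\psi$ is constant. By a general theorem of Coud\`ene \cite{Co} on flows preserving a finite measure on a metric space, there is a set of full measure on which $\psi$ is constant along strong stable and along strong unstable manifolds. Let $G$ be the invariant set of points whose orbit lies in this set at almost all times. It has full measure.

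For $x\in G$ put $\psi_x(t)=\psi(\varphi^tx)$. The periods of $\psi_x$ form a closed subgroup of $\Rr$. By ergodicity it is almost everywhere equal to a fixed group $P$. By Proposition~\ref{nonsingular}, for almost every $(x,y)$ in a small ball $N$ we have $[x,y]\in G$, and therefore $\psi_x=\psi_y(\,\cdot+\tau(x,y))$. Hence
$$
\Delta=\tau(x,y)-\tau(x',y)+\tau(x',y')-\tau(x,y')\in P
$$
for almost every quadruple in $N$, and by continuity for all of them.

Suppose that $P\neq\Rr$. Then $\Delta=0$ on every small ball, by connectedness. Let $\xi,\xi'$ be the backward endpoints at infinity of $x,x'$, and $\eta,\eta'$ the forward endpoints of $y,y'$. Writing $\tau$ in terms of Busemann functions gives
$$
\Delta=2\big[(\xi|\eta)-(\xi'|\eta)+(\xi'|\eta')-(\xi|\eta')\big],
$$
where $(\cdot|\cdot)$ is the Gromov product. By subdivision, this expression vanishes whenever $\xi,\xi'$ and $\eta,\eta'$ are the ends of two disjoint arcs in the sphere at infinity. Let $\eta$ tend to $\xi$. Then $(\xi|\eta)\to\infty$ while the other terms stay bounded, a contradiction. So $P=\Rr$, and $\psi$ is invariant, hence constant. \qed

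\section{Averaging the variational equation}\label{averaging}

In this section we prove Proposition~\ref{regularity}. We use the following elementary fact. Let $k$ be the product of $(1-|w|)_+|w|^{1-d}$ and a polynomial in $w/|w|$, $w\in\Rr^d$. Then
\begin{equation}\label{kernel}
\|k(\cdot+h)-k\|_{L^1}\lesssim|h|^{1/2}.
\end{equation}

\subsection{Mechanical Hamiltonians}

Let $c$ be a continuous function with compact support in a chart of $Q$. Let $\zeta$ be a smooth probability density supported in the unit ball of $\Rr^d$. For large $j$ put $\zeta_j(w)=2^{dj}\zeta(2^jw)$ and $c_j=c*(\zeta_{j+1}-\zeta_j)$. Define
$$
E_j(z)=\sup_J\Big|\int_Jc_j(\pi\varphi^tz)\,dt\Big| ,
$$
where $J$ ranges over the subintervals of $[-T,T]$.

\begin{lemma}\label{average}
$\int E_j\,d\mu\lesssim2^{-j/12}$.
\end{lemma}

\begin{proof}
Let $\tau=2^{-2j/3}$, $q(t)=\pi\varphi^tz$ and $I(z)=\tau^{-1}\int_0^\tau c_j(q(t))\,dt$. Since $\mu$ is invariant,
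\begin{equation}\label{square}
\int I^2d\mu=2\int c_j(q(0))\Big[\tau^{-2}\int_0^\tau(\tau-t)\,c_j(q(t))\,dt\Big]d\mu .
\end{equation}
We have $q(t)=q+tv+O(\tau^2)$, where $q=q(0)$. The function $c_j$ is bounded and $O(2^j)$-Lipschitz. So replacing $q(t)$ by $q+tv$ produces an error $O(2^j\tau^2)$.

Now fix $q$ and average the expression in brackets over $v$, which is uniformly distributed on a sphere of radius $\sigma(q)$. The result is $\int c_j(q+w)k_q(w)\,dw$. Here $k_q$ is a fixed multiple of $(1-|w|)_+|w|^{1-d}$, transported as a density by the scaling of ratio $\tau\sigma(q)$ and by a linear map of bounded distortion. The kernel $\zeta_{j+1}-\zeta_j$ has mean zero and is supported in the ball of radius $2^{-j}$. So \eqref{kernel} bounds the result by $C(2^{-j}/\tau\sigma(q))^{1/2}$. With \eqref{speed} we get
$$
\int I^2d\mu\lesssim2^j\tau^2+(2^{-j}/\tau)^{1/2}\lesssim2^{-j/6}.
$$
Finally, $E_j\lesssim\tau+\tau\sum_{|i|\leq T/\tau}|I\circ\varphi^{i\tau}|$. Integration gives the claim.
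\end{proof}

\begin{proof}[Proof of Proposition~\ref{regularity}(1)]
In canonical coordinates over a chart of $Q$, the derivative of the Hamiltonian vector field has the form
$$
DX_H(q,p)=B_0(q,p)+\sum_ic^{(i)}(q)\,B_i(q,p).
$$
Here the matrices $B_i$ are of class $C^1$, and the $c^{(i)}$ are the second partial derivatives of the coefficients of $g^{-1}$, $\alpha$ and $V$. Cover $\pi(\EE)$ by finitely many charts, and cut off the $c^{(i)}$ near the boundary of each. This can be done so that every short orbit segment, together with its neighbours, stays over a region where one of the cutoffs equals $1$. Put
$$
L_T=C\Big(1+\sum_i\sum_j2^{j/24}E_j^{(i)}\Big),
$$
where $i$ runs over the coefficients of all the charts. By Lemma~\ref{average}, $L_T\in L^1(\mu)$. Also $L_T(z)\lesssim L_{T+1}(\varphi^tz)$ for $|t|\leq1$. Integrating over a flowbox shows that $L_T$ is integrable on transverse discs.

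Consider a short piece of the orbit segment $\varphi^{[-T,T]}z$, and let $Y$ be the fundamental solution of the variational equation along it. Let $Y^k$ be the solution along the same piece when each $c^{(i)}$ is replaced by $c^{(i)}*\zeta_k$. Then $Y^k$ is an $O(2^k)$-Lipschitz function of $z$. The series $c^{(i)}-c^{(i)}*\zeta_k=\sum_{j\geq k}c_j^{(i)}$ converges uniformly. So Duhamel's formula gives
$$
Y-Y^k=\sum_i\sum_{j\geq k}\int c_j^{(i)}(q(t))\,G_i(t)\,dt ,
$$
with matrices $G_i$ that are uniformly bounded and uniformly Lipschitz in $t$. Integrating by parts,
$$
\|Y-Y^k\|\lesssim\sum_i\sum_{j\geq k}E_j^{(i)}(z)\lesssim2^{-k/24}L_T(z).
$$
For two close points $z,w$ choose $2^{-k}\asymp\dist(z,w)^{1/2}$. We obtain
$$
\|Y(z)-Y(w)\|\lesssim\dist(z,w)^{1/2}+\dist(z,w)^{1/48}(L_T(z)+L_T(w)).
$$
The matrix $D\varphi^t$ is a product of a bounded number of such factors and of Lipschitz changes of coordinates. For distant points the inequality is trivial.
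\end{proof}

\subsection{Geodesic flows}

In the noncompact case we smooth the curvature intrinsically, so that only its bounds enter the constants.

\begin{proof}[Proof of Proposition~\ref{regularity}(2)]
Let $0<r<1$. For $p$ in the universal cover, let $R^r(p)$ be the average of the tensors $R(p')$, parallel transported to $p$ along geodesics, with weight $(1-\dist(p,p')/r)_+$. The tensor field $R^r$ is invariant under deck transformations and satisfies the same pinching as $R$. The holonomy around a small geodesic triangle differs from the identity by at most a constant times its area. It follows that $R^r$ is $O(1/r)$-Lipschitz with respect to parallel transport. Define $\mathsf R^r(v)$ and $U^r(v)$ from $R^r$ as in section~\ref{negative}.

Let $v,v'$ be unit vectors at distance $\delta\leq1$. Choose parallel frames along their geodesics that are initially $O(\delta)$-close. At time $-t$ they are $O(\delta e^{Ct})$-close. So \eqref{riccati} gives, for some $\beta>0$,
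\begin{equation}\label{smoothpart}
|\tr U^r(v)-\tr U^r(v')|\lesssim\int_0^\infty e^{-2\kappa_1t}\min(1,\delta e^{Ct}/r)\,dt\lesssim(\delta/r)^\beta .
\end{equation}

We now estimate $U-U^r$. Let $\tau=r^{1/5}$, and let $I(v)$ be the average of $(\mathsf R-\mathsf R^r)(\varphi^tv)$ over $0\leq t\leq\tau$, computed in a parallel frame. Identity \eqref{square} holds for $\int|I|^2d\mu$, with scalar products of operators in place of products.

Fix the footpoint $p$. Use normal coordinates $w$ on the ball of radius $2\tau$ around $p$, and trivialize tensors by radial parallel transport. Distances and volumes are Euclidean up to factors $1+O(\tau^2)$. Parallel transport between two points of the ball is the identity up to $O(\tau^2)$. Hence, for $|w|\leq\tau$,
$$
R^r=R*\zeta_r+O(\tau^2),
$$
where $\zeta_r$ is the probability density proportional to $(1-|w|/r)_+$. In these coordinates the geodesic of $v$ is exactly $t\mapsto tv$. After averaging over the unit vectors $v$ at $p$, the integrand of \eqref{square} becomes
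$$
\int\big\langle(R-R*\zeta_r)(w),\,\tau^{-d}k(w/\tau)\big\rangle\,dw+O(\tau^2).
$$
The components of $k$ are as in \eqref{kernel}, with uniformly bounded degrees and coefficients. Moving the convolution onto $k$, we get
$$
\int|I|^2d\mu\lesssim(r/\tau)^{1/2}+\tau^2\lesssim r^{2/5}.
$$

Let $E(v)$ be the supremum of $\|\int_J(\mathsf R-\mathsf R^r)(\varphi^tv)\,dt\|$ over the intervals $J\subset[-1,0]$. As in Lemma~\ref{average}, $\int E\,d\mu\lesssim r^{1/5}$. Integrating by parts in \eqref{riccati} on each unit interval gives
$$
\|U-U^r\|\lesssim\sum_{k\geq0}e^{-2\kappa_1k}E\circ\varphi^{-k},
\qquad\text{so}\qquad
\int\|U-U^r\|\,d\mu\lesssim r^{1/5}.
$$
Therefore $L=1+\sum_{j\geq1}2^{j/10}\|U-U^{2^{-j}}\|$ is integrable. Choosing $r=2^{-j}\asymp\delta^{1/2}$ in \eqref{smoothpart}, we conclude that
$$
|\tr U(v)-\tr U(v')|\lesssim\delta^{1/20}(L(v)+L(v'))+\delta^{\beta/2}. \qedhere
$$
\end{proof}

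\section{Proof of Proposition~\ref{nonsingular}}\label{uniform}

To bound the distortion along the orbit of $[x,y]$ we would like to know that this point is typical, which is what we want to prove. We break the circle in two steps. Continuity of $\Theta$ shows that the law of $[x,y]$, seen at resolution $2^{-j}$, has a density of small exponential growth in $j$. The decay of $\omega_j$ beats this growth and then gives bounded distortion.

Fix $\rho\leq1/4$ much smaller than $\rho_0$, and let $N$ be small enough for \eqref{bracket} to hold. Let $\varepsilon>0$, to be chosen below. Put
$$
\osc_\delta(z)=\sup\{|\Theta(w)-\Theta(z)|\colon\dist(w,z)\leq\delta\}.
$$
These functions are uniformly bounded and decrease to $0$ as $\delta\to0$. By the maximal ergodic inequality, almost every $x$ has a $\delta>0$ such that
\begin{equation}\label{birkhoff}
\int_{-t}^t\osc_\delta(\varphi^{t'}x)\,dt'\leq\varepsilon t\qquad\text{for all }t>0 .
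\end{equation}
Absolute continuity is preserved by countable sums. So we may assume that $x$ and $y$ are drawn from subsets of $\Lambda\cap N$ of positive measure on which \eqref{birkhoff} holds with the same $\delta$. Constants may now depend on these subsets and on $\delta$, but never on the integer $n$ below.

\subsection{Approximating the bracket}

Let $z_\infty=[x,y]$ and $r_n=\rho2^{-\theta n}$. Given $x$ and $y$, choose for each $n\geq1$ a random point $z_n$ in
$$
\{w\colon\dist(\varphi^tw,\varphi^tz_\infty)\leq r_n\text{ for }|t|\leq n\},
$$
with law proportional to $e^{S_{-n,n}}d\mu$. By \eqref{bracket}, for $0\leq t\leq n$,
\begin{equation}\label{close}
\dist(\varphi^{-t}z_n,\varphi^{-t}x)\leq2\rho2^{-\theta t},\qquad
\dist(\varphi^{t}z_n,\varphi^{t+\tau}y)\leq2\rho2^{-\theta t}.
\end{equation}
Consider the distortion
$$
D_n=S_{-n,n}(z_n)-S_{-n,0}(x)-S_{0,n}(y).
$$

\begin{lemma}\label{density}
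For every $\lambda$, the law of $z_n$ restricted to the event $D_n\leq\lambda$ is at most $Ce^\lambda\mu$.
\end{lemma}

\begin{proof}
By Lemma~\ref{volumes}(1), the density of $(x,y,z_n)$ with respect to $\mu\times\mu\times\mu$ is $\lesssim r_n^{-(2d-1)}e^{S_{-n,n}(z_n)}$. On the given event this is at most
$$
r_n^{-(2d-1)}\,e^\lambda\,e^{S_{-n,0}(x)}\,e^{S_{0,n}(y)} .
$$
Fix the value of $z_n$ and integrate over the points $x$ and $y$ that satisfy \eqref{close}. By Lemma~\ref{volumes}(2) the integral in $x$ is $\lesssim r_n^d$. By Lemma~\ref{volumes}(3) the integral in $y$ is $\lesssim r_n^{d-1}$.
\end{proof}

By Lemma~\ref{volumes}(4), $|D_n|$ is bounded by a constant times
\begin{equation}\label{distortion}
1+\int_0^n\Big(|\Theta(\varphi^{-t}z_n)-\Theta(\varphi^{-t}x)|+|\Theta(\varphi^{t}z_n)-\Theta(\varphi^{t+\tau}y)|\Big)dt .
\end{equation}
The distances in \eqref{close} are smaller than $\delta$ after a bounded time. So \eqref{birkhoff} gives $|D_n|\leq C+C_1\varepsilon n$, where $C_1$ depends only on the flow. By Lemma~\ref{density},
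\begin{equation}\label{crude}
\text{the law of $z_n$ is at most }Ce^{C_1\varepsilon n}\mu .
\end{equation}
We choose $\varepsilon$ so that $e^{C_1\varepsilon/\theta}\leq2^{s/2}$, where $s$ is the exponent in Lemma~\ref{thick}.

\subsection{Bounded distortion}

\begin{lemma}\label{bootstrap}
If $|t|\leq n$ and $j>\theta|t|$, then $\Ee\,\omega_j(\varphi^tz_n)\lesssim2^{-sj/2}$.
\end{lemma}

\begin{proof}
Let $n'=\min(n,\lceil j/\theta\rceil)$, so that $|t|\leq n'$. Either $n'=n$, or
$$
\dist(\varphi^tz_n,\varphi^tz_{n'})\leq2r_{n'}\leq2^{-j}.
$$
In both cases $\omega_j(\varphi^tz_n)\lesssim\omega_{j-1}(\varphi^tz_{n'})$, by Lemma~\ref{thick}. By \eqref{crude} and the invariance of $\mu$, the expectation is $\lesssim e^{C_1\varepsilon n'}2^{-sj}\lesssim2^{-sj/2}$.
\end{proof}

By \eqref{close} and Lemma~\ref{thick}, the integrand in \eqref{distortion} is bounded by a constant times
$$
\sum_{j>\theta t}\Big(\omega_j(\varphi^{-t}z_n)+\omega_j(\varphi^{t}z_n)+\omega_j(\varphi^{-t}x)+\omega_j(\varphi^{t+\tau}y)\Big).
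$$
The first two terms are controlled by Lemma~\ref{bootstrap}. The laws of $x$ and $y$ are bounded by a multiple of $\mu$, and the shift $\tau$ disappears after a change of variable in $t$. Hence
$$
\Ee|D_n|\lesssim1+\int_0^\infty\sum_{j>\theta t}2^{-sj/2}\,dt\lesssim1 .
$$
Since $z_n\to z_\infty$, Lemma~\ref{density} and Markov's inequality give, for every open set $O$ and every $\lambda>0$,
$$
\Pp(z_\infty\in O)\leq\liminf_n\Pp(z_n\in O)\leq\frac C\lambda+Ce^\lambda\mu(O).
$$
Thus the law of $[x,y]$ is absolutely continuous.

\subsection{Points of an unstable manifold}

Let now $z_\infty$ be chosen in $W^u(x)$ according to its volume. Repeat the construction on the time interval $[-n,0]$, with $D_n=S_{-n,0}(z_n)-S_{-n,0}(x)$. Given $x$, the probability that $z_\infty$ lies within $r_n$ of a prescribed point is $\lesssim r_n^{d-1}$. This replaces the integral in $y$ in the proof of Lemma~\ref{density}. The rest of the argument is unchanged, with the terms for positive times omitted. Proposition~\ref{nonsingular} is proved. \qed

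\section{Proof of Proposition~\ref{pesin}}\label{nonuniform}

We use the notation of section~\ref{admissible}. In this section $|\cdot|$ and all Jacobians are Euclidean. Slopes refer to the Lyapunov norms unless otherwise stated.

\subsection{Entropy}

Fix $\chi>0$, $\varepsilon=\chi/2$, $\ell_0>1$ and $\delta>0$ much smaller than $\chi$. Let $\Gamma$ be the set where all positive exponents exceed $2\chi$ and $\ell\leq\ell_0$. Let $T(x)$ be the first return time to $\Gamma$. For $x\in\Gamma$ put
$$
\varrho(x)=\Big(\frac\delta{\ell_0}\prod_{k=0}^{T(x)-1}\frac1{C_2L(f^kx)}\Big)^{1+2/s},
$$
where $C_2$ is a large constant. By Kac's formula, $\log\varrho$ is integrable on $\Gamma$. By Ma\~n\'e's lemma \cite{Ma}, $\Gamma$ has a countable partition of finite entropy whose atom at $x$ has diameter at most $\varrho(x)$, for almost every $x$. Add to it the complement of $\Gamma$, and refine by the value of $\lfloor\log L\rfloor$. The resulting partition $\PP$ has finite entropy, because $\log L$ is integrable.

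Let $x\in\Gamma$, let $n$ be a return time of $x$ to $\Gamma$, and let $Z$ be the atom of $\bigvee_{k<n}f^{-k}\PP$ containing $x$. For $y\in Z$ and $k<n$ we have $L(f^ky)\leq eL(f^kx)$. So, by \eqref{taylor}, the $k$-th iterate multiplies distances in $f^kZ$ by at most $CL(f^kx)$. At each return to $\Gamma$ the distance to the orbit of $x$ is at most $\varrho$, and between returns $\ell$ grows by at most $e^\varepsilon$ per step. By the choice of $\varrho$, it follows that for $y,y'\in Z$ and $k<n$,
$$
f^{k+1}y-f^{k+1}y'=(A(f^kx)+\Delta)(f^ky-f^ky'),\qquad A(f^ky)=A(f^kx)+\Delta',
$$
where $\Delta$ and $\Delta'$ have norm at most $\delta$ for the Lyapunov norms along the orbit of $x$.

Cut $Z$ into slices parallel to $E^u(x)$. The difference of two points of a slice stays in the cone of slope $1$ around $E^u$, and its unstable component grows. Hence $f^n$, followed by the projection to $E^u(f^nx)$, is an injective Lipschitz map of the slice into a bounded set. At density points of the slice, its derivative is $A^n(y)$ followed by the same projection. Its Jacobian is therefore $\gtrsim(1-C\delta)^nJ_n(x)$, with $C$ depending only on the dimension. The area formula and Fubini's theorem give
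$$
\nu(Z)\lesssim(1-C\delta)^{-n}J_n(x)^{-1}.
$$
By the Shannon--McMillan--Breiman theorem, $h_\nu(f)+2C\delta$ is at least the integral over $\Gamma$ of the sum of the positive exponents. Letting $\ell_0\to\infty$, then $\delta\to0$, then $\chi\to0$, we obtain (1).

\subsection{Smooth extensions}

We turn to (2). Let $\chi>0$, and put $\theta=\chi/2$, $\eta=s\theta/4$ and $\varepsilon=\eta/2$. By the theorems of Lusin and Egorov, every subset of positive measure of the hyperbolic set contains, for some $\chi$ and $\ell_0$, a compact set $\Gamma$ of positive measure on which:
\begin{itemize}
\item no exponent lies in $[-2\chi,2\chi]$, and $\ell\leq\ell_0$;
\item $E^u$ and $E^s$ are continuous, of constant dimensions $u$ and $m-u$;
\item the forward and backward empirical measures of $x$ converge uniformly to the same limit $\beta(x)$.
\end{itemize}
A level set of $\beta$ of positive measure is an ergodic component. So, by exhaustion, it is enough to show that $\beta$ is constant on a subset of $\Gamma$ of positive measure. Constants may now depend on $\chi$ and $\ell_0$.

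By \eqref{taylor} and Whitney's extension theorem \cite[Chapter VI]{St}, for each $k\geq0$ there is a map $F_k\colon\Rr^m\to\Rr^m$, of $C^{1+s}$ norm $\lesssim e^{\varepsilon k}$, such that
$$
F_k=f\quad\text{and}\quad DF_k=A\qquad\text{on }\{L\leq\ell_0e^{\varepsilon k}\}.
$$
Write $F^k=F_{k-1}\circ\dots\circ F_0$. Since $L(f^kx)\leq\ell_0e^{\varepsilon k}$ for $x\in\Gamma$, we have $F^k=f^k$ and $DF^k=A^k$ on $\Gamma$, for every $k\geq 0$. The maps $F_k$ need not preserve volume.

Let $\varrho_k=\varrho_0e^{-\theta k/2}$, with $\varrho_0$ small. For $y\in\Gamma$, cut off the nonlinear part of $F_k$ at $f^ky$ outside the ball $B(f^ky,\varrho_k)$. This gives a map $F_{y,k}$ of $\Rr^m$ that equals $F_k$ on that ball. In the Lyapunov norms along the orbit of $y$,
$$
\|DF_{y,k}-A(f^ky)\|\lesssim e^{2\varepsilon k}\varrho_k^s=\varrho_0^se^{-\eta k}
$$
everywhere. So these maps form a small, summable perturbation of a hyperbolic linear sequence.

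Fix a large $n$. Let $F_y^k$ be the compositions of the maps $F_{y,k}$, and let $P_y(z)$ be the component in $E^u(f^ny)$ of $F_y^n(z)-f^ny$. The usual cone arguments give the following.
\begin{itemize}
\item[(a)] The level sets of $P_y$ are graphs over $E^s(y)$ of slope $O(\varrho_0^s)$. A plane of slope at most $1$ over $E^u(y)$ is mapped by $F_y^n$ onto a graph over $E^u(f^ny)$ of slope $O(e^{-\eta n})$. As $\varepsilon<\eta$, the Euclidean slope of this graph tends to zero as $n\to\infty$.
\item[(b)] On such a plane $P_y$ is a diffeomorphism with Jacobian $\asymp J_n(y)$. Indeed, the $k$-th step contributes the Jacobian of $A(f^ky)$ on $E^u$, times a factor $1+O(\varrho_0^se^{-\eta k})$.
\item[(c)] For $k\leq n$,
$$
|F_y^k(z)-f^ky|\lesssim e^{-3\chi k/4}|z-y|+e^{\varepsilon n}|P_y(z)| .
$$
Indeed, the difference of the two orbits is either in the unstable cone at time $k$, and then grows until time $n$, or it has been contracted since time $0$. Together with (a), this also gives
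$$
|F_y^n(z)-f^ny|=(1+o(1))\,|P_y(z)|+O(e^{-3\chi n/4}|z-y|).
$$
\end{itemize}

\subsection{Tubes}

Let $x_0$ be a Lebesgue density point of $\Gamma$, and put $\Gamma_r=\Gamma\cap B(x_0,r)$. Let $K$ be a constant, fixed below. For $y\in\Gamma_r$ define
$$
\TT(y)=\{z\in B(x_0,Kr)\colon|P_y(z)|\leq e^{-\theta n}\}.
$$
We take $r$ small and then $n$ large. By (c), the $F_y$-orbit of a point $z\in\TT(y)$ stays within $\varrho_k/2$ of $f^ky$ for $k\leq n$. So it is also its $F$-orbit, and $|F^nz-f^ny|\leq2e^{-\theta n}$.

\begin{lemma}\label{overlap}
For every $z$,
$$
\int_{\Gamma_r}1_{\TT(y)}(z)\,J_n(y)\,dy\lesssim r^{m-u}e^{-u\theta n}.
$$
\end{lemma}

\begin{proof}
Fix one point $y\in\Gamma_r$ with $z\in\TT(y)$, and let $y'$ be another. Both orbits follow the $F$-orbit of $z$. So $|f^ky'-f^ky|\leq\varrho_k$ for $k\leq n$, and $|f^ny'-f^ny|\leq4e^{-\theta n}$. In particular, the orbit of $y'$ is its $F_y$-orbit, and $DF_y^n(y')=A^n(y')$.

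By (c), $|P_y(y')|\lesssim e^{-\theta n}$. The plane $E^u(y')$ has slope at most $1$ over $E^u(y)$, because $r$ is small. So (a) and (b) give $J_n(y')\asymp J_n(y)$. Finally, slice $B(x_0,r)$ by planes parallel to $E^u(y)$. By (b), the set of possible points $y'$ has volume $\lesssim r^{m-u}e^{-u\theta n}/J_n(y)$.
\end{proof}

Apply the same construction to $f^{-1}$. For $x\in\Gamma_r$ we obtain a map $P_x^-$ with values in $E^s(f^{-n}x)$, a Jacobian $J_n^-(x)$ and a tube $\TT^-(x)$. Lemma~\ref{overlap} holds for them with $u$ and $m-u$ exchanged.

Let $x,y\in\Gamma_r$. By (a), the level sets of $P_y$ and of $P_x^-$ are uniformly transverse graphs, and any two of them meet in exactly one point. By (b), the map $(P_y,P_x^-)$ is therefore a diffeomorphism of $\Rr^m$ with Jacobian $\asymp J_n(y)J_n^-(x)$. The level sets corresponding to values of norm at most $e^{-\theta n}$ pass within $o(1)$ of $y$ and of $x$, respectively. So they meet inside $B(x_0,Kr)$, for a suitable constant $K$ independent of $r$ and $n$. Consequently,
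\begin{equation}\label{crossing}
\Leb\big(\TT(y)\cap\TT^-(x)\big)\asymp\frac{e^{-m\theta n}}{J_n(y)\,J_n^-(x)} .
\end{equation}

\subsection{Ergodic components}

Choose $x$ and $y$ independently and uniformly in $\Gamma_r$, and then $z$ uniformly in $\TT(y)\cap\TT^-(x)$. We have $\Leb(\Gamma_r)\asymp r^m$. By \eqref{crossing} and Lemma~\ref{overlap}, the density of $z$ is at most a constant times
$$
r^{-2m}\,e^{m\theta n}\cdot r^{m-u}e^{-u\theta n}\cdot r^{u}e^{-(m-u)\theta n}=r^{-m}.
$$
The constant is independent of $r$ and $n$. Thus
$$
\Pp(z\notin\Gamma)\lesssim r^{-m}\Leb\big(B(x_0,Kr)\setminus\Gamma\big).
$$
Since $x_0$ is a density point, we can fix $r$ so that this probability is at most $1/2$ for all large $n$.

If $z\in\Gamma$, its $F$-orbit is its true orbit, in both time directions. Then $|f^kz-f^ky|\leq\varrho_k$ and $|f^{-k}z-f^{-k}x|\leq\varrho_k$ for $0\leq k\leq n$. Empirical measures converge uniformly on $\Gamma$. So both $\beta(x)$ and $\beta(y)$ are at weak distance $o(1)$ from $\beta(z)$, uniformly as $n\to\infty$.

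The law of $(x,y)$ does not depend on $n$. Hence $\beta(x)=\beta(y)$ with probability at least $1/2$. By Fubini's theorem, $\beta$ is constant on a subset of $\Gamma$ of positive measure. This completes the proof of Proposition~\ref{pesin}. \qed

\end{document}
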